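\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\D}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbf H}
\newcommand{\bQ}{\mathbf Q}
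\newcommand{\bT}{\mathbf T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\MB}{\mathsf{MB}}
\newcommand{\MLoc}{\mathsf{MLoc}}
\newcommand{\Det}{\mathsf{det}}
\newcommand{\Ht}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\sW}{\mathsf W}
\newcommand{\Jb}{\overline J}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\End}{\on{End}}
\newcommand{\Hilb}{\on{Hilb}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Barr}{\on{Bar}}
\newcommand{\dR}{\on{dR}}
\newcommand{\ot}{\otimes}
\newcommand{\sm}{\smallsetminus}

\title{Mirabolic Langlands Duality over an Arbitrary Base Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove mirabolic Langlands duality for a curve over any commutative ring, with any non-resonant twisting parameter. The derived category of twisted crystalline $\D$-modules on the stack of mirabolic bundles is equivalent to the quasicoherent derived category of the space of mirabolic local systems. Neither category is localized or completed. The equivalence commutes with base change and has the Hecke eigenvalue property. This extends a theorem of Nevins on generic local systems over a field of characteristic $p$.
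\end{abstract}

\maketitle

\section{Introduction}
Nevins \cite{Ne} proved a geometric Langlands equivalence for mirabolic bundles on a curve in characteristic $p$. It is defined over a locus of smooth spectral curves, and its construction depends on the large center of the ring of differential operators. We show that the duality holds for the whole categories and over any base ring, including rings of mixed characteristic. Nevins's theorem is the generic part of the reduction modulo $p$ of an algebraic equivalence defined over a localization of $\Z[\lambda]$.

\subsection{Mirabolic Langlands Duality over a Ring}
Let $R$ be a commutative ring. Let $X$ be a smooth projective curve over $R$ with geometrically connected fibers of genus $g\geq1$, and let $b\in X(R)$. Fix $n\geq2$ and put $N=n^2(g-1)+n$. We call $\lambda\in R$ \emph{non-resonant} if
\begin{equation}\label{nonres}
m\lambda+j\in R^\times\qquad\text{for all }1\leq m\leq n\text{ and }j\in\Z.
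\end{equation}
Over a field of characteristic $p$ this says that $p>n$ and $\lambda\notin\mathbb F_p$, which are the hypotheses of \cite{Ne}. Over a field of characteristic zero it excludes the rational numbers of denominator at most $n$.

A \emph{mirabolic bundle} is a pair $E_0\subset E_1$ of rank $n$ bundles such that $E_1/E_0$ is a line bundle on $b$. Let $\MB_d$ be the stack of mirabolic bundles with $\deg E_0=d$, taken modulo scalar automorphisms; equivalently, $E_1/E_0$ is trivialized. It is smooth of relative dimension $N$ and carries the line bundle $\Det=\det(E_0|_b)\ot(E_1/E_0)^{-n}$. Let $\D_{\MB_d}(\lambda)$ denote the crystalline differential operators twisted by $\Det^\lambda$.

Let $\MLoc$ be the moduli space of rank $n$, degree $0$ bundles with a connection having a simple pole at $b$, with residue conjugate to $\on{diag}(-\lambda,\dots,-\lambda,(n-1)\lambda)$. Let $\cV$ be the universal connection.

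\begin{thm}\label{thm1}
Let $R$ be any commutative ring, let $\lambda\in R$ be non-resonant, and let $d\in\Z$. There is a finitely presented $\cO_{\MLoc}\boxtimes\D_{\MB_d}(\lambda)$-module $\cK$, flat over $\MLoc$, whose integral transform is an equivalence
\[
\Phi:\ D_{\on{qcoh}}(\MLoc)\xrightarrow{\ \sim\ }D\big(\D_{\MB_d}(\lambda)\big).
\]
The formation of $\cK$ commutes with every base change $R\to R'$.
\end{thm}

Modification along the mirabolic line gives an equivalence $\bT$ between the categories of $\D$-modules in consecutive degrees. Composing $\bT^{-1}$ with the first Hecke functor gives a functor $\bH$ from modules on $\MB_d$ to modules on $\MB_d\times X$ with a logarithmic pole at $b$ (Section \ref{hecke}). There is also a Whittaker module $\delta$, which quantizes the Hitchin section (Section \ref{whit}).

\begin{thm}\label{thm2}
We have $\bH\circ\Phi\simeq\Phi\circ(-\ot\cV)$ and $\Phi(\cO)\cong\delta[-N]$.
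\end{thm}

Over a field of characteristic $p$, the functor $\Phi$ is linear over the Hitchin base. The stacks used in \cite{Ne} are disjoint unions of trivial $\Gm$-gerbes over copies of ours. Restricting $\Phi$ to generic spectral curves therefore gives an equivalence between the two categories of \cite[Theorem 1.1]{Ne}.

\subsection{Integral Eigensheaves}
Applying $\Phi$ to the structure sheaf of a section of $\MLoc$ gives the following.

\begin{corollary}
For $V\in\MLoc(R)$, the twisted $\D$-module $\cK_V$ is finitely presented and flat over $R$, and $\bH\cK_V\cong\cK_V\boxtimes V$. Moreover $\on{Ext}^i(\cK_V,\cK_V)\cong\bigwedge^iT_V\MLoc$ is a projective $R$-module of rank $\binom{2N}{i}$.
\end{corollary}

An integral model of a connection thus determines an integral model of its eigensheaf. By Section \ref{charp}, its reduction modulo $p$ is supported on the Hitchin fiber given by the $p$-curvature of $V$. For $g=1$ these modules are the eigenstates of the quantum elliptic Calogero--Moser system in the sense of \cite[\S1.2]{Ne}.

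\subsection{Earlier Work}
Nevins's proof follows Bezrukavnikov--Braverman \cite{BB} and rests on the Azumaya property \cite{BMR}. Chen--Zhu \cite{CZ} extended \cite{BB} to reductive groups, and Shen \cite{Sh} to parabolic bundles with nilpotent residues, in both cases over a generic part of the Hitchin base. Groechenig \cite{Gr} extended \cite{BB} to integral spectral curves for large $p$, using Arinkin's autoduality \cite{Ar3}. In characteristic zero, the unramified equivalence is proved in the series that begins with \cite{GR}. For tame ramification see \cite{Ar1,Fa}.

All of these results are over a field. We know of no earlier de Rham Langlands equivalence in rank greater than one between the unlocalized categories over a base of mixed characteristic.

\subsection{Methods}
The main step is a formula for $\cK$ that makes sense over any ring. The diagonal of $\MLoc$ is the zero scheme of a regular section $s$ of a vector bundle $\cE$, as in \cite{ES}. The map $s^\vee:\cE^\vee\to\cO$ has an automorphic counterpart $\varepsilon:\bA\to\on{id}$, where $\bA$ is a variant of the averaging functor of \cite{FGV}. (Averaging functors are applied to Whittaker objects also in \cite{ALB}.)

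Transporting the Koszul complex of $s$ by means of symmetric groups would require inverting large factorials. We use instead the bar complex
\[
\cdots\to\bA^2\delta\to\bA\delta\to\delta .
\]
It is not a resolution. However, on each fiber its top cohomology is the desired kernel, and the next cohomology vanishes. This gap forces the top cohomology to be flat over $R$, and we take it as $\cK$.

In characteristic $p$ we follow \cite{BB,Ne,Gr}. Non-resonance makes every spectral curve integral. The autoduality theorems of \cite{Ar3,MRV} require $p>N$ or characteristic zero, because they use Haiman's theorem \cite{Ha}. We prove the substitute that we need for all odd $p$ by iterating an idea from \cite{BFG}.

Characteristic zero does not follow formally, since a module that is not coherent can vanish modulo every prime without being zero. We prove two coherence statements that justify reduction modulo $p$. The second uses a simple form of Drinfeld's compactification of the diagonal of the stack of bundles.

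Sections \ref{tdo}--\ref{hecke} set up the categories and functors, and Section \ref{kernel} constructs $\cK$. Sections \ref{jac} and \ref{charp} treat fields of characteristic $p$. Section \ref{main} proves the two theorems.

\subsection{Future Directions}
We prove nothing for resonant $\lambda$. There reducible local systems can occur, and by \cite{AG} one expects that the spectral category must be enlarged. We also treat only the first Hecke functor, whereas \cite{Ne} states the eigenvalue property for all the fundamental ones.

\subsection{Notation and Conventions}\label{conv}
Throughout, $\lambda$ is non-resonant, so $n!$ is invertible. Derived categories are unbounded stable $\infty$-categories, and functors and fibers are derived. We write $\omega=\Omega^1_{X/R}$, and $z$ for a local equation of $b$. Frobenius twists are omitted except in Section \ref{procesi}.

We call $R$ \emph{universal} if $R=R_0[\lambda][(m\lambda+j)^{-1}]$, with $m,j$ as in \eqref{nonres}, where $\lambda$ is a variable and $(X,b)$ is defined over a domain $R_0$ smooth over $\Z$. Such a ring is a regular domain of finite dimension, and its points of positive characteristic are dense. The stack of pointed curves is the quotient of a smooth $\Z$-scheme by a general linear group. Hence any $(R,X,b,\lambda)$ is obtained, Zariski locally, from a universal one.

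\section{Twisted Differential Operators over a Ring}\label{tdo}
This section fixes the categories and explains how we pass to fibers.

\subsection{Basics}
On a smooth $R$-scheme with a line bundle, $\D(\lambda)$ is the twisted enveloping algebra of the tangent sheaf, as in \cite[\S2.1]{Ne}. For a smooth stack, $D(\D(\lambda))$ is the limit of the derived categories of its smooth charts under $\cO$-module pullback. It has a left and right complete $t$-structure for which these pullbacks are exact. The category over an $R$-algebra $R'$ is the category of $R'$-modules in the category over $R$.

For a smooth quasi-compact representable map $f$, the Spencer resolution shows that the right adjoint $f_*$ of $f^*$ is relative de Rham cohomology. It commutes with base change.

We write $\cC_d=D(\D_{\MB_d}(\lambda))$. Over a noetherian ring, a complex is \emph{pseudo-coherent} if it is bounded above with coherent cohomology.

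\begin{lemma}\label{fibers}
Let $R$ be noetherian, and let $\cM$ be a complex of twisted $\D$-modules on a quasi-compact stack, possibly with $\cO$-module parameters in a flat $R$-space of finite type.
\begin{enumerate}
\item If all fibers $\cM_s$, $s\in\Spec R$, vanish, then $\cM=0$. If $R$ is regular of dimension $m$ and all $\cM_s$ lie in $D^{\leq a}$, then $\cM\in D^{\leq a+m}$.
\item If $\cM$ is pseudo-coherent, the set $\{s:H^i(\cM_s)\neq0\}$ is constructible. If it is empty, then $H^i(\cM\ot P)=0$ for every $R$-module $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds for any complex of $R$-modules, by the filtration by codimension of support. Constructibility follows from generic freeness, applied to the associated graded of a good filtration.

For the last claim it suffices to take $P=R/\mathfrak p$. Suppose the prime $\mathfrak p$ is maximal with $H^i(\cM\ot R/\mathfrak p)\neq0$. This coherent module has zero generic fiber, so it is killed by some $a\notin\mathfrak p$. But $a$ acts surjectively, because $H^i(\cM\ot R/(\mathfrak p,a))=0$.
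\end{proof}

\subsection{The Azumaya Property}\label{azumaya}
Let $k$ be algebraically closed of characteristic $p$, and put $c=\lambda^p-\lambda$. For a smooth $k$-scheme $Z$, the algebra $\D_Z(\lambda)$ is Azumaya over the twisted cotangent bundle $T^*_Z(c)$ \cite{BMR}. We call its modules \emph{twisted sheaves}, and its splitting modules \emph{twisted line bundles}.

For $f:Z\to W$, the two Azumaya algebras on $T^*_W(c)\times_WZ$ are canonically Morita equivalent. Inverse and direct images of $\D$-modules are given by pulling and pushing along
\[
T^*_Z(c)\leftarrow T^*_W(c)\times_WZ\to T^*_W(c);
\]
see \cite[\S\S3.6--3.9]{BB} and \cite[\S2.3]{Ne}. In particular, twisted sheaves make sense for stacks.

\begin{lemma}
Let $\cY$ be a smooth $k$-stack such that $M=T^*_\cY(c)$ is a smooth algebraic space of dimension $2\dim\cY$. Then $D(\D_\cY(\lambda))$ is the derived category of twisted sheaves on $M$.
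\end{lemma}
\begin{proof}
Let $Z_\bullet$ be the \v Cech nerve of an atlas. The embedding $i_m:M\times_\cY Z_m\to T^*_{Z_m}(c)$ is regular, with normal bundle $\Omega^1_{Z_m/\cY}$. The $p$-curvature of a module on $\cY$ vanishes along the fibers of $Z_m\to\cY$. Thus $\cF\mapsto(i_{m*}\cF)$ is an equivalence of hearts.

The complex $\RHom(i_{m*}\cF,i_{m*}\cG)$ has a natural filtration with graded pieces $\RHom(\cF,\cG\ot\Omega^j_{Z_m/\cY})[-j]$. For $j=0$ the totalization over $m$ is $\RHom_M(\cF,\cG)$. For $j>0$ it vanishes: locally on $M$ the atlas has a section, and then $Z_\bullet$ is homotopy equivalent to a constant object. The bounded categories therefore agree, and so do their completions.
\end{proof}

\section{Mirabolic Bundles and Twisted Local Systems}
This section collects the geometric consequences of non-resonance.

\subsection{Decomposable Bundles}
\begin{lemma}\label{decomp}
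Let $R$ be noetherian, and let $\cY\subset\MB_d$ be an open substack containing all indecomposable geometric points. Restriction to $\cY$ is a $t$-exact equivalence on twisted $\D$-modules, and it detects coherence. One can take $\cY$ quasi-compact.
\end{lemma}
\begin{proof}
A decomposable point has a summand of some rank $m$, with $1\leq m<n$, that does not contain the mirabolic line. Scaling this summand gives a group $\Gm$ of automorphisms, acting on $\Det$ with weight $m$. On the $\cO$-module fiber of a twisted $\D$-module its weights are integers, while its Lie algebra acts by $m\lambda$. The fiber is therefore zero.

Hence local cohomology along $\MB_d\sm\cY$ vanishes, and restriction is an equivalence. It detects coherence because, on a quasi-compact open substack, a module is the union of its coherent submodules. Finally, a mirabolic bundle with a large gap in its Harder--Narasimhan slopes is decomposable.
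\end{proof}

We may therefore treat $\MB_d$ as quasi-compact.

\subsection{Local Systems}
We shall need other degrees temporarily. Let $\MLoc^e$ parametrize logarithmic connections $V$ of rank $n$ and degree $e$ with $V_b=V'\oplus V''$, where the residue is $-\lambda$ on $V'$ and $(n-1)\lambda-e$ on $V''$, and $V''$ is a trivialized line. Thus $\MLoc=\MLoc^0$. For a logarithmic connection $W$ write $\dR(W)=[W\to W\ot\omega(b)]$, in degrees $0$ and $1$.

\begin{lemma}\label{loc}
A nonzero horizontal map between geometric points of $\MLoc^e$ is an isomorphism. The stack $\MLoc^e$ is a smooth algebraic space of finite type over $R$, of relative dimension $2N$.
\end{lemma}
\begin{proof}
Suppose $V$ has a proper nonzero invariant subbundle. Then this subbundle or the quotient has scalar residue $-\lambda$. If its rank is $m$, the residue theorem makes $m\lambda$ an integer, which is excluded. So $V$ is irreducible. This proves the first claim and bounds the Harder--Narasimhan slopes.

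Deformations are governed by the subcomplex of $\dR(\End V)$ in which residues of forms are block off-diagonal. Its $H^2$ is dual to the scalars, so it is detected by the trace. The trace of an obstruction is the obstruction for $\det V$, which vanishes. The Euler characteristic is $-n^2(2g-1)+1+(n-1)^2=2-2N$.
\end{proof}

For a pair $(V_1,V_2)$, let $C^+\subset\dR(V_1^\vee\ot V_2)$ be the subcomplex in which residues of forms have zero component in $\Hom(V_1',V_2')$. Evaluation at $b$ gives a map $C^+\to\Hom(V_1'',V_2'')=\cO$. Let $C$ be its kernel. On $\MLoc^e\times\MLoc^e$ we obtain a boundary map
\[
s:\cO\to\cE:=R\Gamma(X,C)[1].
\]

\begin{lemma}\label{diag}
The complex $\cE$ is a vector bundle of rank $2N$, and $s$ is a regular section whose zero scheme is the diagonal. In particular $\MLoc^e$ is separated.
\end{lemma}
\begin{proof}
At a geometric point, $H^0(C)$ and the Serre dual of $H^2(C)$ consist of horizontal maps that are not invertible at $b$. Both vanish by Lemma \ref{loc}. The Euler characteristic is $-n^2(2g-1)-1+(n-1)^2=-2N$. The section $s$ vanishes on a family exactly when there is a horizontal map $V_1\to V_2$ that is the identity on $V''$. Its zero scheme is thus the diagonal, which has codimension $2N$.
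\end{proof}

\subsection{Spectral Curves}\label{spectral}
Let $\rho:X^\sharp\to X$ be the non-separated curve in which $b$ is replaced by two sections $b',b''$. Such curves also appear in \cite{Ar1}. We twist differential operators and cotangent bundles on $X^\sharp$ by $\cO(b'+(1-n)b'')$.

Let $k$ be algebraically closed with $n!\neq0$, and let $c\in k^\times$. Put $M_d=T^*_{\MB_d}(c)$ and $S=T^*_{X^\sharp}(c)$. The surface $S$ is quasi-projective. Indeed, it is obtained from the total space of $\omega(b)$ by blowing up the points with residues $-c$ and $(n-1)c$, and removing the strict transform of the fiber over $b$.

We use the following facts from \cite[\S\S3.2, 3.4, 3.5]{Ne}.
\begin{itemize}
\item The stack $M_d$ parametrizes Higgs fields on $E_0$ with a simple pole at $b$ and diagonalizable residue, equal to $(n-1)c$ on the mirabolic line and to $-c$ on a complement.
\item The spectral curves $\Sigma$ have genus $N$. They are parametrized by an affine space $\Ht$, an iterated torsor under the spaces $H^0(\omega^i(b))$, $1\leq i\leq n$.
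\item In characteristic $p>n$, the general spectral curve is smooth.
\end{itemize}

Over the formal disc at $b$, such a Higgs bundle splits into two summands with scalar residues. Each summand is a sheaf on one chart of $S$. Thus $M_d$ parametrizes sheaves on $S$ that are finite and flat of rank $n$ over $X$, with rank one over $b''$. In particular $\Sigma\subset S$, and $\Sigma$ meets the fiber over $b''$ transversally in one point $\sigma$. This is the point at infinity in \cite{Ne}.

\begin{prop}\label{bnr}\mbox{}
\begin{enumerate}
\item Every spectral curve is integral. The stack $M_d$ is a relative compactified Jacobian of $\Sigma/\Ht$, and it is smooth of dimension $2N$.
\item In characteristic $p$, with $c=\lambda^p-\lambda$, the functor $\rho_*$ identifies the moduli space of rank one torsion-free twisted sheaves on $\Sigma/\Ht$ with $\coprod_{p\mid e}\MLoc^e$. A twisted line bundle on $\Sigma$ exists \'etale locally on $\Ht$. In particular $\MLoc^e\to\Ht$ is proper.
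\end{enumerate}
\end{prop}
\begin{proof}
If $\Sigma$ is not integral, it has a component of degree $m<n$ that misses $\sigma$. The trace of the tautological form on this component has a single pole, with residue $-mc\neq0$. This is impossible. So the spectral sheaves are torsion-free of rank one, and hence simple. Stabilizers in $M_d$ are then trivial, which makes the moment map smooth.

For (2), the $p$-curvature of $V$ along $z\partial_z$ is horizontal, with eigenvalues $-c$ and $(n-1)c$ at $b$. It splits $V$ over the formal disc into two connections with scalar residues, and these are modules on the two charts of $X^\sharp$. This construction works in families and is inverse to $\rho_*$. Twisted line bundles exist on each fiber by Tsen's theorem, and they deform because $H^2(\Sigma,\cO)=0$; see \cite[\S3]{Gr}.
\end{proof}

\subsection{The Whittaker Module}\label{whit}
Put $\Lambda_0=\cO$ and $\Lambda_i=\omega^{-i}(-b)$ for $0<i<n$, and let $d_0=\sum\deg\Lambda_i$. Let $\sW$ be the stack of mirabolic bundles with a flag $0=G_0\subset\dots\subset G_n=E_0$ such that:
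\begin{itemize}
\item $G_{i+1}/G_i\cong\Lambda_i$ locally on the base;
\item the mirabolic line lies in $G_2$ but not in $G_1$, so that the saturation $G_2^+\subset E_1$ of $G_2$ is an extension of $\omega^{-1}$ by $\cO$;
\item the extensions $G_2^+$ and $G_{i+2}/G_i$, $1\leq i\leq n-2$, are nonsplit on every fiber.
\end{itemize}

\begin{lemma}\label{delta}
The stack $\sW$ is smooth over $R$, the map $\sW\to\MB_{d_0}$ is an immersion, and $\Det|_\sW$ is pulled back from $R$. For noetherian $R$, the direct image $\delta_0\in\cC_{d_0}$ of $\cO_\sW$ is coherent and $R$-flat. Over an algebraically closed field of characteristic $p$, it is a twisted line bundle on the section $\Sigma\mapsto\cO_\Sigma$ of $M_{d_0}\to\Ht$.
\end{lemma}
\begin{proof}
On $\sW$, the space $\Hom(\Lambda_i,E_0/G_i)$ has rank one after any base change. This follows from degrees and, for $g=1$, from the nonsplitting. The flag is therefore unique, and it is cut out step by step by flattening strata. This gives the immersion.

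The $n-1$ extension classes lie in $H^1(\omega)=R$. They identify with one another the line bundles on the base by which the $\Lambda_i$ are twisted. So we may fix the graded pieces and set each class equal to $1$. This presents $\sW$ as a tower of smooth stacks of extensions, and it makes $\Det$ constant.

Now work over an algebraically closed field, with any $c\neq0$. Let $A$ be the nonsplit extension of $\omega^{-1}$ by $\cO$. The calculation in \cite[\S3.6]{Ne} uses only the class of $\Sigma$ and its finiteness over $X$. It shows that the mirabolic bundle of $\cO_\Sigma$ satisfies
\[
E_0/\cO\cong(\Sym^{n-2}A)^\vee\ot\omega^{1-n}(-b),\qquad G_2^+\cong A.
\]
Since $n!\neq0$, this bundle lies in $\sW$. Conversely, consider a point of $M_{d_0}$ over the closure $\overline\sW$. Its spectral sheaf has degree zero and a nonzero section, so it is $\cO_\Sigma$. Thus no twisted covector lies over $\overline\sW\sm\sW$.

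An indecomposable point does carry a twisted covector, because its infinitesimal automorphisms are nilpotent and so act trivially on $\Det$. Hence $\overline\sW\sm\sW$ consists of decomposable points. By Lemma \ref{decomp} we may remove it, and then $\sW$ is closed. This gives coherence and flatness. In characteristic $p$, $\delta_0$ is a twisted line bundle on the twisted conormal bundle of $\sW$. That bundle is reduced, and we have just determined its points.
\end{proof}

\section{Hecke Correspondences}\label{hecke}
We now define $\bT$ and $\bH$ over $R$ and show that they preserve pseudo-coherence.

\subsection{The Correspondence and Its Twisting}
Let $Y$ parametrize, modulo scalars, inclusions $E_\bullet\subset F_\bullet$ of mirabolic bundles such that $F_0/E_0$ and $F_1/E_1$ have length one and the same support $x$. There are projections
\[
\MB_d\times X\xleftarrow{\ \pi\ }Y\xrightarrow{\ q\ }\MB_{d+1}.
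\]
Near $b$, write $E_0\to E_1$ as $\on{diag}(z,1,\dots,1)$. Then $F_\bullet$ is given by two lines $[u_0:u']$ and $[v_0:v']$ such that $(zu_0,u')$ lies on the second. So $Y$ is the blow-up of a $\mathbb P^{n-1}$-bundle over $\MB_d\times X$ along $z=u'=0$.

It follows that $\pi$ is projective and semistable, with $\pi^{-1}(b)=\Gamma'+\Gamma''$, where $\Gamma''=\{F_0=E_1\}$ is the exceptional divisor. By duality, $Y\to\MB_{d+1}\times X$ is also semistable, and $q$ is smooth. The map $E_1/E_0\to F_1/F_0$ vanishes simply along $\Gamma''$, so
\begin{equation}\label{twist}
q^*\Det\cong\pi^*\Det\ot\cO\big(\Gamma'+(1-n)\Gamma''\big).
\end{equation}

Put $Y^\circ=Y\sm(\Gamma'\cap\Gamma'')$. Sending $\Gamma'$ to $b'$ and $\Gamma''$ to $b''$ gives a smooth map $\pi^\circ:Y^\circ\to\MB_d\times X^\sharp$. By \eqref{twist} we may define
\[
\bH^\sharp=\pi^\circ_*q^*[n-1]:\ \cC_{d+1}\to D\big(\D_{\MB_d\times X^\sharp}(\lambda)\big).
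\]
Over $X\sm b$ this is the usual Hecke functor. Let $\bT:\cC_{d+1}\to\cC_d$ be its fiber at $b''$.

The object $\rho_*\bH^\sharp\cM$ has a logarithmic connection along $X$. Its fiber at $b$ is the sum of the fibers of $\bH^\sharp\cM$ at $b'$ and $b''$. The residue acts on these by $-\lambda$ and $(n-1)\lambda$.

\subsection{Finiteness and Invertibility}
\begin{lemma}\label{coh}
Let $R$ be noetherian. If $\cM$ is pseudo-coherent, then $\rho_*\bH^\sharp\cM$ is pseudo-coherent over $\D_{\MB_d}(\lambda)\boxtimes\cO_X$.
\end{lemma}
\begin{proof}
Up to shift, this object is the direct image from $Y^\circ$ of the relative logarithmic de Rham complex $\Omega^\bullet_\pi(\log)\ot q^*\cM$. We claim that $Y^\circ$ can be replaced by $Y$.

Near $\Gamma'\cap\Gamma''$ write $z=uv$. The local cohomology of $q^*\cM$ along $u=v=0$ is filtered by pole order. On the graded piece $u^{-i}v^{-j}$, the vertical logarithmic field $u\partial_u-v\partial_v$ acts by $\pm n\lambda+j-i$, which is a unit. By Cartan's homotopy formula, the de Rham complex of the local cohomology is acyclic. This proves the claim.

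Since $Y\to\MB_{d+1}\times X$ is log smooth, $q^*\cM$ is pseudo-coherent over the logarithmic differential operators of $Y$ relative to $X$. Over a chart of $\MB_d$, resolve it by modules induced from vector bundles. The direct image of such a module is induced from a coherent complex, because $\pi$ is projective.
\end{proof}

\begin{lemma}\label{radon}
The functor $\bT$ is an equivalence. Its inverse is right $t$-exact and preserves pseudo-coherence.
\end{lemma}
\begin{proof}
This is the invertibility of a twisted Radon transform; we check it over $R$. Over the stack of bundles $E_1=F_0$, the stacks $\MB_{d+1}$ and $\MB_d$ are dual projective bundles $P$ and $P^\vee$. The locus $\Gamma''\sm\Gamma'$ is the complement $U$ of the incidence divisor $\langle\xi,v\rangle=0$. The claim is local on the base, so we may take $P=\mathbb P^{n-1}_R$. By \eqref{twist}, the kernel of $\bT$ is $\cO_U\langle\xi,v\rangle^\mu$ with $\mu=\pm n\lambda$.

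For $\nu\in\mu+\Z$ we have
\[
\partial_\xi^\alpha\langle\xi,v\rangle^\nu=\nu(\nu-1)\cdots(\nu-|\alpha|+1)\,v^\alpha\langle\xi,v\rangle^{\nu-|\alpha|},
\]
and the coefficient is a unit. Hence the part of the kernel of degree $\nu$ in $v$ is the $\D$-module on $P^\vee$ induced from the line bundle spanned by $\langle\xi,v\rangle^\nu$. So $\bT$ matches the compact generators $\D\ot\cO(j)$ of the two categories.

The map induced on $\RHom$ between two generators is the action of differential operators in $v$ on a power of $\langle\xi,v\rangle$. It is an isomorphism by the same formula with $\xi$ and $v$ interchanged. The statements about $\bT^{-1}$ follow by resolving modules by the generators.
\end{proof}

We put $\bH=\rho_*\bH^\sharp\bT^{-1}$ and $\delta=\bT^{d_0-d}\delta_0\in\cC_d$. Both commute with base change in $R$. If $R$ is regular of finite dimension, coherent modules on charts are perfect, so $\bT^{-1}$ and $\bH$ also preserve bounded coherent complexes.

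\section{Construction of the Kernel}\label{kernel}
This section constructs the kernel over $R$, assuming the duality on geometric fibers. Fix $d$ and $e$, and let $L=\MLoc^e$. Let $\cC_L$ be the derived category of $\cO_L\boxtimes\D_{\MB_d}(\lambda)$-modules.

\begin{defn}
An \emph{eigenkernel} is a coherent module $\cK\in\cC_L$, flat over $L$ and with nonzero fiber at every point of $L$, such that $\bH\cK\cong\cK\ot\cV$ and $\Phi^\cK(\cO)\cong\delta[-N]$. A point of $\Spec R$ is \emph{good} if, over the algebraic closure of its residue field, there is an eigenkernel for which $\Phi^\cK$ is an equivalence.
\end{defn}

\subsection{The Averaging Functor}
The functor $\cM\mapsto\cM\ot\cV$ takes $\cC_L$ to modules with a logarithmic connection along $X$. It has the left adjoint
\[
Q(\cN)=R\Gamma\big(X,\dR(\cV^\vee\ot\cN(-b))\big)[2].
\]
On induced modules this adjunction is Serre duality. Put $W=\Hom(\cV_b,\cN_b)$. The triangle $\cN(-b)\to\cN\to\cN_b$ gives a boundary map
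\[
[W\xrightarrow{\on{res}}W]\to Q(\cN),
\]
where the source lies in degrees $-1$ and $0$.

Take $\cN=\bH\cM$, so that $\cN_b=\cN'\oplus\cM$. The residue is zero on the block $W'=\Hom(\cV',\cN')$, so $W'[1]$ maps to $Q(\cN)$. Define
\[
\bQ\cM=\on{Cone}\big(W'[1]\to Q(\bH\cM)\big).
\]
The block $\Hom(\cV'',\cM)=\cM$ in degree $0$ gives a map $\eta:\cM\to\bQ\cM$. Let $\varepsilon:\bA\cM\to\cM$ be the fiber of $\eta$. By Section \ref{hecke}, the functors $\bA$ and $\bQ$ preserve pseudo-coherence, commute with base change, and carry $D^{\leq0}$ into some $D^{\leq a}$.

\begin{lemma}\label{transport}
Let $\cK$ be an eigenkernel, and suppose $L\to\Spec R$ is surjective. Then $e=0$ in $R$, and the functor $\Phi^\cK\ot\on{id}:D_{\on{qcoh}}(L\times L)\to\cC_L$ carries tensoring with $s^\vee:\cE^\vee\to\cO$ to $\varepsilon:\bA\to\on{id}$.
\end{lemma}
\begin{proof}
The residue $\theta$ on $(\bH\cK)_b$ satisfies $(\theta+\lambda)(\theta-(n-1)\lambda)=0$. On $\cK\ot\cV''$ this reads $(n\lambda-e)e=0$. Since $\cK$ is faithfully flat over $R$, we get $e=0$ in $R$.

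The Hecke isomorphism therefore respects the two eigenspaces at $b$. After composing it with an automorphism of $\cK$, we may assume that it is the identity on the second. It remains to compute the construction for $\cN=V_1$ and $\cV=V_2$. The dual of $Q$ is $R\Gamma(X,\dR(V_1^\vee\ot V_2))$, and the dual of the boundary map is restriction to $b$. So the dual of $\eta$ is the map $R\Gamma(X,C^+)\to\cO$ used to define $s$.
\end{proof}

\subsection{The Bar Complex}
View $\delta$ as an object of $\cC_L$ that is constant along $L$. Define
\[
\Barr_r=\big[\bA^r\delta\to\dots\to\bA\delta\to\delta\big][-N].
\]
The differential is the alternating sum of the maps obtained by applying $\varepsilon$ to one factor. These maps form an augmented semisimplicial object, so the total complex is defined in the $\infty$-category. The identifications $\bA\circ\bA^i=\bA^{i+1}$ give a null-homotopy of the composite
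\begin{equation}\label{null}
\bA\Barr_r\xrightarrow{\ \varepsilon\ }\Barr_r\to\Barr_{r+1}.
\end{equation}
Let $a$ bound the cohomological dimension of the fibers of $L\to\Spec R$, and take $r\geq a+2$.

\begin{lemma}\label{gap}
Let $\cK^0$ be an eigenkernel over a field. Then $\tau^{\geq-1}\Barr_r\cong\cK^0$, compatibly as $r$ increases. Moreover $\tau^{\geq-1}\bA\Barr_r\cong\bA\cK^0$, and this is a sheaf in degree $0$. The map $\delta[-N]\to\Barr_r\to\cK^0$ induces an isomorphism $\delta[-N]\to\Phi^{\cK^0}(\cO)$.
\end{lemma}
\begin{proof}
By Lemma \ref{transport}, $\Barr_r$ is the transform of the complex
\[
(\cE^\vee)^{\ot r}\to\dots\to\cE^\vee\ot\cE^\vee\to\cE^\vee\to\cO
\]
on $L\times L$. Its $H^0$ is $\cO_\Delta$. Its $H^{-1}$ vanishes, because $s$ is regular and the image of $\cE^\vee\ot\cE^\vee$ consists of the Koszul relations. For $i>-r$ its $H^i$ is an $\cO_\Delta$-module, since $u\ot-$ is a null-homotopy of multiplication by $s^\vee(u)$.

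The transform is exact on $\cO_\Delta$-modules and takes $\cO_\Delta$ to $\cK^0$. The remaining sheaf $H^{-r}$ contributes in degrees at most $a-r\leq-2$. The same reasoning applies after tensoring with $\cE^\vee$. The last map is the transform of $\cO\to\cO_\Delta$.
\end{proof}

\begin{prop}\label{lift}
Let $R$ be noetherian, and put $\cK=H^0(\Barr_r)$.
\begin{enumerate}
\item If every point of $\Spec R$ is good, then $\cK$ is an eigenkernel, and its fibers are the given eigenkernels.
\item Suppose $R$ is a regular domain of finite dimension in which good points are dense. Then the same holds after inverting a nonzero element, except that $\delta[-N]\to\Phi^\cK(\cO)$ is only asserted to be an isomorphism at good points.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemmas \ref{gap} and \ref{fibers}, $\Barr_r\in D^{\leq0}$, and $H^{-1}(\Barr_r\ot P)=0$ for every $R$-module $P$. The latter group surjects onto $\on{Tor}_1(\cK,P)$. So $\cK$ is flat over $R$ and has the stated fibers. Lemma \ref{fibers}, applied over charts of $L$, shows that $\cK$ is flat over $L$. The map $\delta[-N]\to\Phi^\cK(\cO)$ is an isomorphism because it is one on all fibers.

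The same two lemmas show that $\cK=H^0(\Barr_{r+1})$, that $\bA\cK$ is a sheaf, and that $H^0(\bA\Barr_r)\to\bA\cK$ is onto. By \eqref{null}, the map $\varepsilon:\bA\cK\to\cK$ is therefore zero. So $\eta:\cK\to\bQ\cK$ has a retraction, which is unique because $\Hom(\bA\cK[1],\cK)=0$.

The composite $Q(\bH\cK)\to\bQ\cK\to\cK$ is adjoint to a map $\bH\cK\to\cK\ot\cV$. On a good fiber, the normalized Hecke isomorphism also gives a retraction of $\eta$. By uniqueness, it is the fiber of our map. Hence our map is an isomorphism.

(2) Apart from the assertion about $\Phi^\cK(\cO)$, the proof uses finitely many conditions on the fibers of bounded coherent complexes over $\Spec R$ or over $L$. Each fails over a constructible subset of $\Spec R$ that contains no good point. Such a subset is nowhere dense, and we remove its closure.
\end{proof}

\section{Fourier--Mukai Duality for Compactified Jacobians}\label{jac}
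In this section $k$ is algebraically closed of odd characteristic $p$. We may assume that it is uncountable. We follow Arinkin \cite{Ar2,Ar3}, replacing the steps that need a large characteristic. For large $p$, the Hecke property below is due to Groechenig \cite{Gr}.

\subsection{Procesi Sheaves}\label{procesi}
Let $H=\Hilb^m(\Af^2)$. Let $\psi:\widetilde H\to H$ be its normalization in the function field of $(\Af^2)^m$. For a vector bundle $E$ on $\Af^2$, let $\sP^+(E)$ and $\sP^-(E)$ be the invariants and anti-invariants of $S_m$ in $\psi_*(E^{\boxtimes m}|_{\widetilde H})$. These sheaves are reflexive.

The punctual Hilbert scheme of length $j$ is irreducible of dimension $j-1$ in every characteristic \cite{Pr}. Hence the non-curvilinear locus has codimension at least $3$ in $H$.

\begin{prop}\label{free}
The sheaves $\sP^\pm_r=\sP^\pm(\cO^r)$ are locally free for all $r$ and $m$.
\end{prop}
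\begin{proof}
In codimension one, $\psi$ ramifies only along the discriminant, with inertia $\Z/2$. So the pairing $\sP^+_r\ot\sP^-_r\to\sP^-_1$ is perfect in codimension one, and $\sP_r^+$ is locally free if and only if $\sP^-_r$ is. The claim holds for $r=1$, and $\sP^\pm_r$ is a summand of $\sP^\pm_{r+1}$. It is thus enough to pass from $r$ to $pr$.

\smallskip\noindent\emph{Step 1. Quantization.}
Let $W=k[\hbar]\langle x,y\rangle/(yx-xy-\hbar)$. It is free over the central subring $k[\hbar,x^p,y^p]$. Over the locus of distinct points in $H^{(1)}\times\Af^1_\hbar$, the algebra $W^{\boxtimes m}$ and its right module $(W^r)^{\boxtimes m}$ descend to vector bundles $\cA$ and $\cB$.

Let $H_x\subset H$ be the open set where $x$ embeds the subscheme in $\Af^1$. Then $H_x=T^*(\Af^m/S_m)$, and $\psi^{-1}(H_x)=H_x\times_{\Af^m/S_m}\Af^m$. Let $\cA_x$ be the Rees algebra of differential operators on $\Af^m/S_m$. Let $\cB_x$ be the right $\cA_x$-module induced from $((k[x]^r)^{\ot m})^{S_m}$. The latter is a sum of rings of invariants of Young subgroups, so it is free over the symmetric polynomials. Thus $\cA_x$ and $\cB_x$ are vector bundles on $H_x^{(1)}\times\Af^1$ that extend $\cA$ and $\cB$.

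The same construction applies to any nonzero linear form, and these charts cover the curvilinear locus. To see that two of them agree, say those for $x$ and $y$, it suffices to look at the generic point of the discriminant. There only two points collide. We split off the other points and the center of mass, \'etale locally. We are left with relative coordinates $x,y$ on which the transposition acts by $-1$; rescale them so that $yx-xy=\hbar$. Then $\cA_x$ is generated by $x^2$ and $t=x^{-1}y$, and
\[
\cB_x=(\Sym^2k^r\ot\cA_x)\oplus({\textstyle\bigwedge^2}k^r\ot x\cA_x).
\]
The central element $t^p$ is a unit at this point. We have $y^{-1}x=t^{-1}$, $y^2=(x^2t+\hbar)t$ and $y=xt$. Hence $\cA_x=\cA_y$ and $\cB_x=\cB_y$. The same formulas show that at this point
\begin{equation}\label{lattice}
(W^{\ot2})^{S_2}\subset\cA,\qquad\cB=((W^r)^{\ot2})^{S_2}\cdot\cA.
\end{equation}
Extend $\cB$ to a reflexive sheaf on $H^{(1)}\times\Af^1$.

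\smallskip\noindent\emph{Step 2. The sheaf $\cB$ is locally free.}
The sheaf $\cB/\hbar$ embeds in the vector bundle $\on{Fr}_*\sP^+_r$, with equality on the curvilinear locus. Suppose the cokernel is nonzero, and localize at a generic point $\mathfrak m$ of its support. Since the codimension in $H^{(1)}$ is at least $3$, the cokernel is $H^1_{\mathfrak m}(\cB/\hbar)$, and $H^2_{\mathfrak m}(\cB/\hbar)=0$.

So $\hbar$ acts surjectively on $H^2_{\mathfrak m}(\cB)$. This module is finitely generated, because $\cB$ is reflexive, and therefore it vanishes. As $H^1_{\mathfrak m}(\cB)=0$, the cokernel is zero, a contradiction.

Thus $\cB$ is locally free along $\hbar=0$. It is equivariant for the scaling action with weights $(1,1,2)$ on $(x,y,\hbar)$, and every orbit has a limit with $\hbar=0$. So $\cB$ is locally free everywhere.

\smallskip\noindent\emph{Step 3. Specialization to $\hbar=1$.}
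Work over the henselization of $\Sym^m\Af^{2(1)}$ at the origin, where the discriminant is irreducible. Split the Weyl algebra near the origin as $\End(\cO^p)$. At the generic point of the discriminant $\cA$ is Azumaya, so it is the endomorphism ring of a lattice in the generic fiber of $\sP^+_p$.

Decompose $k^p\ot k^p$ into its symmetric and alternating parts. The algebra $(W^{\ot2})^{S_2}$ generates the order of block matrices whose diagonal blocks are even, and whose off-diagonal blocks are odd, regular functions on the double cover. Up to scaling, the only lattices for this order are $\sP^+_p$ and $\sP^-_p$. By \eqref{lattice},
\[
\cB|_{\hbar=1}\cong\mathcal Hom(\sP^\pm_p,\sP^\pm_{pr})
\]
for one choice of sign. This holds in codimension one, and hence everywhere by reflexivity. Since $\sP^\pm_p$ has the line bundle $\sP^\pm_1$ as a summand, $\sP^\pm_{pr}$ is locally free over the origin. By scaling, it is locally free everywhere.
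\end{proof}

\subsection{The Poincar\'e Sheaf}
Let $C\to B$ be a flat projective family of integral curves of genus $N$ with planar singularities, where $B$ is of finite type over $k$. Let $\sigma$ be a section of the smooth locus. Let $J\subset\Jb$ be the Jacobian and the compactified Jacobian, with zero section $\zeta$. Let $\cF$ be the universal sheaf, trivialized along $\sigma$.

Let $\cZ$ parametrize inclusions $G\subset G'$ of rank one torsion-free sheaves with colength one and $G\in\Jb$. Define $\pi:\cZ\to\Jb\times_BC$ by $(G,\on{supp}G'/G)$, and $q:\cZ\to\Jb$ by $G'(-\sigma)$.

\begin{thm}\label{fm}
The map $\cZ\to B$ is flat and a local complete intersection, with integral fibers of dimension $N+1$. \'Etale locally on $B$ there is a sheaf $\cP$ on $\Jb\times_B\Jb$, flat over both factors and extending the Poincar\'e bundle, such that:
\begin{enumerate}
\item $\Phi^\cP$ is an equivalence, and $\Phi^\cP(\cO)\cong\zeta_*\cO[-N]$;
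\item $(1\times\pi)_*(1\times q)^*\cP\cong\cP\ot\cF$, where $\cF$ is taken on the first factor.
\end{enumerate}
\end{thm}

We prove identities between kernels that are stable under base change. So we may assume that $B$ is smooth over the stack of such curves. We use the following facts, valid in every characteristic; see \cite{AIK} and \cite[Proposition 6, Theorems 8 and 10]{Ar2}.
\begin{itemize}
\item The spaces $B$ and $\Jb$ are smooth. Curves of geometric genus $\tilde g$ have codimension at least $N-\tilde g$ in $B$.
\item The spaces $\Jb$ and $\Hilb^m(C/B)$ are flat local complete intersections over $B$, with integral fibers of dimensions $N$ and $m$. For large $m$, the Abel map $D\mapsto I_D^\vee(-m\sigma)$ is smooth and surjective.
\item The Poincar\'e line bundle is defined on $J\times_B\Jb$. Its direct image to $J$ is $\zeta_*\cO[-N]$, locally on $B$.
\end{itemize}
The complement of $J\times_BJ$ in $\Jb\times_B\Jb$ has codimension at least $2$. Let $\cP$ be the underived direct image of the Poincar\'e bundle from this open set.

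\begin{lemma}\label{cm}
The sheaf $\cP$ is maximal Cohen--Macaulay.
\end{lemma}
\begin{proof}
We check this at a point $(D,F)$ of $\Hilb^m(C/B)\times_B\Jb$. \'Etale locally near $D$ and $F$, embed the family of curves in $\Af^2\times\Jb$ with equation $f$. Choose a free resolution $E_1\to E_0$ of $\cF$.

Apply the functor $\sP^-$ to the associated simplicial sheaf and normalize. The functor has degree $m$, so the resulting complex has length at most $m$ \cite{DP}. Its terms are locally free by Proposition \ref{free}.

For $\tau\in k$, multiplication by $1+\tau f$ on $E_\bullet$ is homotopic to the identity. Hence $\prod_i(1+\tau f(z_i))$ acts as the identity on homology, where the $z_i$ are the points of the subscheme. So the homology is supported where all $z_i$ lie on the curve. This locus has codimension $m$. At its generic points of codimension $m$, the subscheme is curvilinear and supported at smooth points of the curve. By the acyclicity lemma, the complex resolves a Cohen--Macaulay sheaf $\cQ$ of codimension $m$.

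Write $E^{[m]}$ for the tautological sheaf with fiber $H^0(E\ot\cO_D)$. On the curvilinear locus, antisymmetrization $\bigwedge^mE^{[m]}\to\sP^-(E)$ is onto, as one sees on $H_x$. So there $\cQ$ is a quotient of $\bigwedge^m\cF^{[m]}$. Where $\cF$ is invertible, the latter is a line bundle on the subscheme $\Hilb^m(C/B)\times_B\Jb$.

Since $\cQ$ has no embedded points, it is scheme-theoretically supported on this subscheme. It is nonzero at reduced divisors. Therefore it equals $\det\cF^{[m]}$ wherever $D$ lies in the smooth locus and $F\in J$. Up to a line bundle, this is the pullback of the Poincar\'e bundle. The complement has codimension at least $2$, so $\cQ$ is locally isomorphic to the pullback of $\cP$.
\end{proof}

As $\Jb\times_B\Jb$ is Gorenstein, $\cP^\vee$ is also maximal Cohen--Macaulay. As $\Jb$ is smooth, both sheaves are flat over each factor.

\begin{lemma}\label{Z}
The scheme $\cZ$ is a local complete intersection, flat over $C$ of relative dimension $N$. Its fibers over $B$ are integral, and $\pi_*\cO=\cO$.
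\end{lemma}
\begin{proof}
The scheme $\cZ$ is the projectivization of $G^\vee$. Locally on an ambient surface, $G^\vee$ is the cokernel of an $r\times r$ matrix whose determinant defines $C$. So $\cZ$ is cut out by $r$ linear equations in a $\mathbb P^{r-1}$-bundle.

Let $d_j$ be the dimension of the space of nested punctual subschemes of the plane of lengths $j$ and $j+1$. The number of generators of a punctual ideal exceeds the socle dimension of its quotient by one. Hence $d_j=d_{j-1}+1$, and so $d_j=j$; compare \cite{EL}.

Under the Abel map, the fiber of $\cZ$ over $x\in C$ pulls back to the space of pairs $D\subset D'$ on the curve that differ at $x$. The stratum where $D$ has length $j$ at $x$ has dimension at most $d_j+(m-j)=m$. So the fiber has dimension at most $N$.

The equations therefore form a regular sequence on each fiber, which gives flatness. Their Koszul complex gives $\pi_*\cO=\cO$. In a fiber over $B$, the locus where $x$ is a smooth point is dense and integral.
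\end{proof}

\begin{proof}[Proof of Theorem \ref{fm}]
Let $(Z,T)$ be either $(\Jb,B)$ or $(\cZ,C)$. Let $a_1,a_2:Z\to\Jb$ be the identity maps in the first case, and the maps $G$ and $q$ in the second. The sheaf $a_1^*\cP^\vee\ot a_2^*\cP$ on $\Jb\times_BZ\times_B\Jb$ is maximal Cohen--Macaulay. Let $\cG$ be its direct image to $\Jb\times_BT\times_B\Jb$, along a flat projective map of relative dimension $N$.

We first bound the support of $\cG$. Let $(F_1,x,F_2)$ lie in it. The group $J$ acts on the fiber $Z_x$, and $\cP(F,G\ot\ell)\cong\cP(F,G)\ot\cP(F,\ell)$ for $\ell\in J$. So a nonzero cohomology space $\mathsf V$ of the fiber of $\cG$ satisfies $\mathsf V\ot\cO_J\cong\mathsf V\ot\Xi$, where $\Xi=(\cP_{F_1}^\vee\ot\cP_{F_2})|_J$. Taking determinants shows that $\Xi$ is torsion. Restricting along the Abel map, $F_1^{-1}\ot F_2$ is torsion on the smooth locus of the curve.

If we replace $F_1$ by $F_1\ot\ell$, this condition confines the pullback of $\ell$ to the normalization to a countable set. Hence the support has codimension at least $\tilde g$ in each $J\times J$-stable stratum of a fiber over $T$. In total it has codimension at least $N$. Its part outside $J\times_BT\times_BJ$ has codimension greater than $N$.

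Now $\cG\in D^{\leq N}$. By Grothendieck duality, its depth at each point $y$ is at least $\on{codim}y$. Applying this at a generic point of the support of its lowest cohomology sheaf shows that $\cG[N]$ is a sheaf. The depth bound then says that this sheaf is Cohen--Macaulay of codimension $N$. Its generic points lie in $J\times_BT\times_BJ$.

In the first case, $\cG[N]$ is $\cO_\Delta$ over $J\times_BJ$ by the third fact above. It is therefore a maximal Cohen--Macaulay sheaf on $\Delta$ that agrees with $\cO_\Delta$ off codimension $2$. So it is $\cO_\Delta$. Since $\cP$ is symmetric, $\cP^\vee[N]$ is a two-sided inverse kernel. It takes $\zeta_*\cO$ to $\cO[N]$, which proves (1).

For (2), suppose first that $F$ is invertible. Then $\cP(F,G'(-\sigma))=\cP(F,G)\ot F_x$, so (2) holds over this open set because $\pi_*\cO=\cO$. In the second case $\cG[N]$ is the left side of (2), composed with the inverse kernel. So it agrees with $\Delta_*\cF$ over $J\times_BC\times_BJ$. As before, it agrees with $\Delta_*\cF$ everywhere.
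\end{proof}

\section{Duality in Characteristic $p$}\label{charp}
Let $k$ be algebraically closed of characteristic $p$, and let $c=\lambda^p-\lambda$. We apply Section \ref{jac} to $\Sigma/\Ht$. Each $M_d$ is identified with $\Jb$ by twisting by a multiple of $\sigma$.

\subsection{Hecke Operators}
\begin{lemma}\label{micro}
There is a twisted line bundle $\cL_d$ on $\cZ$ such that $\bH^\sharp\cM=\pi_*(\cL_d\ot q^*\cM)$ as a twisted complex on $M_d\times S$. The functor $\bT$ is translation by $\sigma$, composed with a Morita equivalence.
\end{lemma}
\begin{proof}
By Section \ref{azumaya}, we must intersect the covectors on $Y^\circ$ pulled back by $q$ with those pulled back by $\pi^\circ$. Consider the tangent vectors that reglue $E_\bullet$ and $F_\bullet$ simultaneously at an auxiliary point. Agreement on these vectors says that the two Higgs fields coincide. These vectors span the relative tangent space of $Y^\circ\to X^\sharp$, since the pairs in one fiber are locally isomorphic. The one remaining condition determines the point of $S$.

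So the intersection parametrizes colength one inclusions of Higgs bundles, that is, of spectral sheaves. Every such inclusion lies over $Y^\circ$. Indeed, if $F_0=E_1$, then $F_1/E_0=G(2\sigma)/G$ is not killed by $z$, whereas it is killed by $z$ on $\Gamma'\cap\Gamma''$. The intersection is therefore $\cZ$. The point of $S$ is the support of $G'/G$. This holds over $X\sm b$ by the calculation in \cite{BB} and \cite[\S5.2]{Ne}, and hence everywhere, since $\cZ$ is integral.

By Theorem \ref{fm}, $\cZ$ has the expected dimension $2N+1$. On charts, the two smooth subschemes are therefore Tor-independent, and base change gives the formula. Restricting it to $b''$ describes $\bT$.
\end{proof}

In particular $\bH$ is linear over $\Ht$.

\begin{lemma}\label{split}
\'Etale locally on $\Ht$ there are twisted line bundles $\cS$ on $\Sigma$ and $\cS_M$ on $M_d$ that identify $\bH^\sharp\bT^{-1}$ with the untwisted functor $\pi_*q^*$.
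\end{lemma}
\begin{proof}
Work over a strict henselization of $\Ht$, and choose $\cS$ by Proposition \ref{bnr}. Let $C$ be the generic fiber of $\Sigma$, which is smooth, and let $J$ be its Jacobian.

\smallskip\noindent\emph{Existence of $\cS_M$.}
Consider modifications at $m$ distinct unordered points of $X\sm b$. Let $U\subset\Sym^mC$ be the open set of divisors whose image in $X\sm b$ is reduced. The argument of Lemma \ref{micro}, restricted to $G=\cO_C$, compares two Azumaya algebras on $U$. It shows that the pullback of the one on $M_{d_0+m}$ is equivalent to the pullback of differential operators on the configuration space. The latter is split by the descent of $\cS^{\boxtimes m}$.

For large $m$, the map $U\to\on{Pic}^m(C)$ has a rational section. So the Brauer class on $M_{d_0+m}$ vanishes at the generic point. It then vanishes everywhere, since $M_{d_0+m}$ is regular. Using $\bT$, we obtain splittings in all degrees.

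With these choices $\cL_d$ becomes a line bundle $\cN$ on $\cZ$. On the generic fiber $J\times C$ it is trivial along $J\times\sigma$, because we normalized by $\bT$. Its class modulo pullbacks from the two factors is an endomorphism $\phi$ of $J$.

\smallskip\noindent\emph{The class $\phi$ is symmetric.}
Over the open subset of $\Ht$ itself that parametrizes smooth curves, consider on $M_{d-1}\times_\Ht\Sigma\times_\Ht\Sigma$ the ratio of
\[
\cL_d(G(x),y)\ot\cL_{d-1}(G,x)
\]
and the same expression with $x$ and $y$ interchanged. This is an ordinary line bundle. For fixed $G$, its correspondence class on $C\times C$ is $\pm(\phi-\phi^t)$. It is trivial where $x$ and $y$ have distinct images in $X\sm b$, because modifications at distinct points commute.

Its class is thus a combination of the diagonal and the components of the residual divisor in $\Sigma\times_{X\times\Ht}\Sigma$. That divisor is irreducible. Indeed, all its components dominate $X$, and $\Ht$ surjects onto the monic polynomials of degree $n$ on a general cotangent fiber. So $\phi-\phi^t$ is both symmetric and antisymmetric, and hence zero.

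\smallskip\noindent\emph{Removing $\cN$.}
Represent $\phi$ by a line bundle on $C\times C$ rigidified along $\sigma$ in each factor. It is $S_2$-equivariant with trivial action along the diagonal, so it descends to $\Sym^2C$. Take the norm along $\Sym^2C\times\Sym^{m-2}C\to\Sym^mC$. For large $m$ we have $\on{Pic}(\Sym^mC)=\on{Pic}(J)\oplus\Z[\sigma+\Sym^{m-1}C]$. The first component of the norm is a line bundle on $J$ whose associated endomorphism is $\phi$.

Extend this line bundle to $M_d$, and twist $\cS_M$ by its inverse. Then $\phi=0$. Next twist $\cS$ so that $\cN$ is trivial on the locus $G=\cO$, which is a copy of $\Sigma$. Now $\cN$ is trivial on the generic fiber. Since $\cZ$ is normal, with integral fibers over a regular local base, $\cN$ is trivial.
\end{proof}

\subsection{The Equivalence}
\begin{thm}\label{goodp}
For $e=0$, every point of positive characteristic is good.
\end{thm}
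\begin{proof}
Let $\Ht'\to\Ht$ be a connected \'etale neighborhood on which Theorem \ref{fm} and Lemma \ref{split} apply. By Proposition \ref{bnr}, the family $\cF\ot\cS$ identifies $\Jb_{\Ht'}$ with $\MLoc^e\times_\Ht\Ht'$, for some $e$ divisible by $p$. The kernel $\cK^0=\cP\ot\cS_M$ gives an equivalence over $\Ht'$, and $\bH\cK^0\cong\cK^0\ot\cV$. By Lemma \ref{delta}, after shrinking $\Ht'$, this equivalence takes $\cO$ to $\delta[-N]$.

The integer $e$ does not depend on the neighborhood. Any two neighborhoods overlap. On the overlap, a point $V$ of degree $e_1$ gives a nonzero eigenobject. Under the second equivalence this becomes a nonzero complex $\cG$ with $\cG\ot\cV\cong\cG\ot V$, and $\cG$ is bounded coherent. Taking a nonzero cohomology space of a fiber of $\cG$ and comparing degrees gives $e_1=e_2$.

The proof of Lemma \ref{gap} applies over $\Ht'$, with the diagonal replaced by the graph of $\MLoc^e\times_\Ht\Ht'\to\MLoc^e$. So the global module $H^0(\Barr_r)$ pulls back to $\cK^0$. All the conditions used in the proof of Proposition \ref{lift} are \'etale local on $\Ht$, and so is the property of being an equivalence. The point is therefore good for $\MLoc^e$.

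It remains to show that $e=0$. We may assume that our point is a point $s$ of a universal ring $R$. Apply Proposition \ref{lift}(1) to $R_s/\mathfrak m_s^j$. Lemma \ref{transport} gives $e=0$ in this ring, for every $j$. Since $R_s$ is a noetherian domain of characteristic zero, $e=0$.
\end{proof}

\section{Main Equivalence Theorem}\label{main}
From now on $L=\MLoc$. We give a criterion for $\Phi^\cK$ to be an equivalence, use it in characteristic zero, and then prove the theorems.

\subsection{A Criterion}
\begin{lemma}\label{criterion}
Let $R$ be regular of finite dimension, and let $\cK$ be an eigenkernel. Let $\Psi$ be the right adjoint of $\Phi=\Phi^\cK$.
\begin{enumerate}
\item On bounded below objects, $\Psi$ commutes with passage to geometric fibers.
\item If the counit $\Phi\Psi\to\on{id}$ is invertible on bounded below objects, then $\Phi$ is an equivalence.
\end{enumerate}
\end{lemma}
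\begin{proof}
The functor $\Phi$ has finite amplitude, so $\Psi$ carries $D^{\geq0}$ into some $D^{\geq-a}$.

Let $V$ be a geometric point of $L$, with field $k$ and skyscraper sheaf $k_V$. Put $\cQ_V=[\cE^\vee\to\cO]|_{L_k\times V}$. Then $k_V$ is a retract of $\cQ_V^{\ot2N}$. Indeed, a local basis of $\cE^\vee$ writes the Koszul complex as a tensor product of $2N$ two-term complexes, each of which maps to $\cQ_V$. The projection to $H^0$ is a left inverse.

Consider the tensor products $\cF$ of the perfect complexes $R\Gamma(X,\cV(jb))$. The complex $\cQ_V^{\ot2N}$, and hence $k_V$, lies in the thick subcategory generated by the $\cF\ot k$. So these products generate $D_{\on{qcoh}}(L)$. By the Hecke property and Lemma \ref{coh}, each $\Phi\cF$ is pseudo-coherent. Thus $\RHom(\Phi\cF,-)$ commutes, on bounded below objects, with tensoring by $R$-modules, all of which have finite Tor-dimension. This proves (1).

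Suppose $\Phi\cG\in D^{\leq0}$. By Lemma \ref{transport}, $\Phi(\cG\ot\cQ_V^{\ot2N})=\bQ_V^{2N}(\Phi\cG\ot k)$. This lies in $D^{\leq a'}$, with $a'$ independent of $V$ and $\cG$. So does its retract $\cK_V\ot\cG_V$. As $\cK_V$ is a nonzero sheaf, $\cG_V\in D^{\leq a'}$. By Lemma \ref{fibers}, $\cG\in D^{\leq a'+\dim L}$. In particular $\Phi$ is conservative.

Under the hypothesis of (2), the triangle identity now shows that the unit is invertible on bounded below objects. So $\Phi$ is an equivalence on those objects, and both it and its inverse have finite amplitude. Left completeness gives (2).
\end{proof}

\subsection{Two Coherence Statements}\label{finiteness}
In this subsection $R$ is universal, and $X$ has sections $x_0,y$ disjoint from $b$ and from each other. To \emph{shrink} means to invert a nonzero element of $R$.

By \cite{CLO} there is a compactification $j:L\hookrightarrow\overline L$, and we may assume that its boundary $\partial$ is a Cartier divisor. After shrinking, $\overline L$ is flat over $R$.

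\begin{lemma}\label{proper}
Let $U$ be a smooth affine $R$-scheme, and let $\cG$ be a coherent $\cO_L\boxtimes\D_U(\lambda)$-module. Suppose that its fibers of positive characteristic have support proper over $T^*_U(c)$. After shrinking, $j_*\cG$ is coherent, and so $R\Gamma(L,\cG)$ is bounded coherent.
\end{lemma}
\begin{proof}
Choose a coherent extension $\cG_0\subset j_*\cG$. Shrink so that $\cG_0$ and $\cG_0/\cG_0(-\partial)$ are flat over $R$. Then $\cG_{0,s}\subset j_*\cG_s$ for all $s$. In positive characteristic the support of $\cG_s$ is closed in $\overline L\times T^*_U(c)$, so $\cG_{0,s}$ vanishes along $\partial$. These points are dense, so $\cG_0=\cG_0(-\partial)$ after shrinking. Hence $\cG_0=j_*\cG$. The last claim follows from properness of $\overline L$, using a good filtration.
\end{proof}

Fix a quasi-compact $\cY\subset\MB_d$ as in Lemma \ref{decomp}.

\begin{prop}\label{clean}
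There is a smooth cover $f:U\to\cY$ by an affine scheme such that, after shrinking, the bimodule $f^*f_*\D_U(\lambda)$ is bounded coherent.
\end{prop}
\begin{proof}
\emph{A compactification.}
As $\alpha:E_\bullet\to E'_\bullet$ runs over maps between points of $\cY$, the mirabolic bundles $\ker\alpha\oplus(E_\bullet/\ker\alpha)$ form a bounded family. Choose a quasi-compact open $\cY'\supset\cY$ containing them.

Let $Z\to\cY'$ be the torsor of trivializations along a large multiple $D$ of $x_0$, with group $G$. Then $Z$ is a scheme, and maps $\alpha$ are determined by their restrictions to $D$. Let $P$ be the projective space of $n\times n$ matrices over $\cO_D$, and let $W=Z\times Z\times P$. Nonzero maps $\alpha$ up to scalars form a closed subscheme $\overline I\subset W$. Let $h$ be the determinant at $x_0$. Then $I=\overline I\cap\{h\neq0\}$ is $Z\times_{\cY'}Z$.

The bundle $\Det\boxtimes\Det^{-1}$ is trivialized on $I$, so $\cO_I$ has a twisted direct image $\cN$ on $W$. Take for $U$ an affine Zariski cover of $Z|_\cY$. Up to shift and side-changing, our bimodule is the restriction to $U\times U$ of the direct image of $\cN$ along $P$.

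Let $\Theta$ be the sheaf of vector fields on $W$, lifted to $\Det\boxtimes\Det^{-1}$, that are tangent to $I$ and preserve the trivialization there. Let $I'$ be the closure of $I$, of codimension $m$ in $W$. The coherent sheaf $\cG=\mathcal Ext^m(\cO_{I'},\cO_W)$ embeds in $\cN$. It is stable under $\Theta$ and $G\times G$. Let $\cN_0$ be the coherent $\D$-submodule that it generates, so that $\cN=\cN_0[1/h]$.

Shrink so that $\cN_0$ is flat, the formation of $\Theta$ commutes with passage to fibers, and the fibers of $\cG$ have no $h$-torsion. Since $P$ is projective, the direct image of $\cN_0$ is coherent. It suffices to show, on each geometric fiber, that the cone of $\cN_0\to\cN$ has zero direct image over $U\times U$.

\smallskip\noindent\emph{Vector fields.}
Locally on $\overline I$, let $\beta:E'\to E$ be a map over the punctured formal disc at $y$. Reglue $E$ by $1+\epsilon\beta\alpha$ and $E'$ by $1+\epsilon\alpha\beta$. This is compatible with $\alpha$ and changes nothing away from $y$. It defines a vector field on $\overline I$, which extends locally to a section $\xi_\beta$ of $\Theta$ with no component along $P$.

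A twisted covector on $Z\times Z$ is a pair of meromorphic Higgs fields $(\varphi,-\varphi')$. Its value on $\xi_\beta$ is
\begin{equation}\label{symbol}
\on{Res}_y\on{tr}\big(\beta(\alpha\varphi-\varphi'\alpha)\big).
\end{equation}

\smallskip\noindent\emph{Fibers of characteristic $p$.}
The sheaf $\Theta$ is closed under $p$th powers. The $p$-curvature of a section of $\Theta$ kills $\cG$ where $h\neq0$, hence everywhere. Being central, it kills $\cN_0$. So on the support of $\cN_0$ the moment map for $G\times G$ vanishes, and $\alpha\varphi=\varphi'\alpha$ by \eqref{symbol}.

Direct image along $P$ involves only covectors with no component along $P$. For these, the moment map condition says that $\varphi$ and $\varphi'$ are points of $M_d$. By Proposition \ref{bnr}, the nonzero map $\alpha$ is then an isomorphism. So $h$ is invertible on the relevant part of the support, and $\cN_0$ and $\cN$ have the same direct image.

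\smallskip\noindent\emph{Fibers of characteristic zero.}
Let $\cM$ be the kernel or the cokernel of $\cN_0\to\cN$. It is an equivariant twisted $\D$-module supported on $\overline I\sm I$. It is a union of $\cO$-coherent subsheaves $\cM_i$ stable under all $\xi_\beta$. We show that its fiber vanishes at each geometric point $(E,E',\alpha)$ of $\overline I\sm I$ over $\cY\times\cY$.

The kernel $F_\bullet$ of $\alpha$ has rank strictly between $0$ and $n$. Split $E_\bullet\to E_\bullet/F_\bullet$ over the affine curve $X\sm y$ and over the disc at $y$. Then $E$ is obtained from $F\oplus E/F$ by regluing by $1+w$, where $w:E/F\to F$. Write $w=\beta\alpha$ with $\beta:E'\to F$. Regluing by $1+\tau w$ gives a map $\gamma:\Af^1\to\overline I$, with $\gamma(1)$ our point, whose tangent vectors are of the form $\xi_\beta$.

Each cohomology sheaf of $\gamma^*\cM_i$ is therefore coherent and locally carries a connection, compatibly in $i$. So each cohomology sheaf of $\gamma^*\cM$ is a filtered colimit of vector bundles along maps of constant rank.

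At $\gamma(0)$ the bundle splits. Scaling the summand that does not contain the mirabolic line fixes $\alpha$ up to a scalar. As in Lemma \ref{decomp}, the fiber of $\cM$ at $\gamma(0)$ vanishes. Hence $\gamma^*\cM=0$, and the fiber at $\gamma(1)$ vanishes too.
\end{proof}

\subsection{Characteristic Zero}
\begin{prop}\label{generic}
Let $R$ be as in Section \ref{finiteness}. After shrinking, there is an eigenkernel for which $\Phi$ is an equivalence.
\end{prop}
\begin{proof}
By Theorem \ref{goodp}, Proposition \ref{lift}(2) applies. In positive characteristic $\cK$ is supported on $L\times_\Ht M_d$, which is proper over $M_d$. By Lemma \ref{proper}, $\Phi(\cO)$ is coherent after shrinking. So $\delta[-N]\to\Phi(\cO)$ is an isomorphism after further shrinking, and $\cK$ is an eigenkernel.

Let $f:U\to\cY$ be as in Proposition \ref{clean}, and put $\cK_U=f^*\cK$. By Lemma \ref{proper}, we may assume that $j_*\cK_U$ is coherent. It is flat over $\overline L$, and hence perfect. Grothendieck duality on $\overline L$, restricted to $L$, computes the right adjoint of $f^*\Phi$:
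\[
\Psi f_*\cN=R\mathcal Hom_{\cO_L\boxtimes\D_U(\lambda)}(\cK_U,\ \omega_L\boxtimes\cN)[2N].
\]
So $\Psi f_*$ commutes with colimits, and $\cK^\vee=\Psi f_*\D_U(\lambda)$ is a bounded coherent complex of right modules. In positive characteristic it has the same support as $\cK_U$. By Lemma \ref{proper}, applied over $U\times U$ to the cohomology sheaves of $\cK_U\ot\cK^\vee$, the bimodule
\[
f^*\Phi\Psi f_*\D_U(\lambda)=R\Gamma(L,\cK_U\ot\cK^\vee)
\]
is bounded coherent after shrinking.

The counit maps this bimodule to $f^*f_*\D_U(\lambda)$, which is bounded coherent by Proposition \ref{clean}. By Lemma \ref{criterion}(1) and Theorem \ref{goodp}, the map is an isomorphism on all fibers of positive characteristic. By Lemma \ref{fibers}, it is an isomorphism after shrinking.

Taking colimits, the counit is invertible on every object $f_*\cN$. A bounded below object $\cM$ is the totalization of the uniformly bounded below objects $(f_*f^*)^{m+1}\cM$. The functor $\Phi\Psi$ commutes with this totalization, because its amplitude is bounded below. Lemma \ref{criterion}(2) now applies.
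\end{proof}

\begin{thm}\label{good0}
Every point of characteristic zero is good.
\end{thm}
\begin{proof}
Let $(X,b,\lambda)$ be defined over an algebraically closed field $k$ of characteristic zero. Choose a subring $R_0\subset k$, smooth over $\Z$, over which $X,b,x_0,y$ are defined. By Proposition \ref{generic}, all but finitely many non-resonant parameters in $k$ are good for this curve. In particular $\lambda-j$ is good for some integer $j>0$. It remains to show that goodness passes from $\lambda$ to $\lambda+1$.

Tensoring with $\Det$ identifies the two categories of $\D$-modules and preserves $\delta_0$. By \eqref{twist}, it changes $\bH^\sharp$ by the twist $\cO(b'+(1-n)b'')=\rho^*\cO(b)\ot\cO(-nb'')$. It therefore preserves $\bT$ and $\delta$.

If $\rho_*\cN\cong\cK\ot\cV$, then $\rho_*\cN(-b'')\cong\cK\ot\ker(\cV\to\cV'')$. So the new eigenvalue is obtained from $\cV$ by $n$ such modifications and a twist by $\cO(b)$. By non-resonance, each modification keeps the residue diagonalizable and is invertible. Together they give an isomorphism between the spaces $\MLoc$ for $\lambda$ and for $\lambda+1$. Under it, $\cK\ot\Det$ is an eigenkernel for $\lambda+1$, and it defines an equivalence.
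\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
First let $R$ be universal. Every point is good, by Theorems \ref{goodp} and \ref{good0}. By Proposition \ref{lift}(1), $\cK=H^0(\Barr_r)$ is an eigenkernel, and $\Phi^\cK$ is an equivalence on every geometric fiber. By Lemmas \ref{criterion}(1) and \ref{fibers}(1), the counit is invertible on bounded below objects. By Lemma \ref{criterion}(2), $\Phi^\cK$ is an equivalence.

Passing to categories of modules gives the equivalence over any $R$-algebra. Since $\Barr_r\in D^{\leq0}$ commutes with base change, the kernel there is again $H^0(\Barr_r)$. It does not depend on large $r$. The Hecke isomorphism comes from the unique retraction of $\eta$, and the map $\delta[-N]\to\Phi(\cO)$ is canonical.

For a general ring, these objects therefore glue over the Zariski cover of Section \ref{conv}. Being an equivalence is Zariski local on $\Spec R$, so both theorems follow. \qed

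\end{document}
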